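\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fS}{\mathfrak S}
\newcommand{\C}{\mathsf C}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}

\title[Reduced Gromov--Witten classes are tautological]{Reduced Gromov--Witten classes of $K3$, abelian and elliptic surfaces are tautological}
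\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the reduced Gromov--Witten classes of $K3$ and abelian surfaces lie in the tautological cohomology of the moduli space of curves, for all genera, curve classes and insertions. The same holds for non-vertical classes on genus one fibrations over $\PP^1$ with integral fibres.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Tautological classes from curves on surfaces}
Stable maps to a smooth projective variety produce cohomology classes on $\M_{g,n}$, its \emph{Gromov--Witten classes}. Even algebraic cycles on $\M_{g,n}$ can lie outside the \emph{tautological ring} \cite{GP2}, but Gromov--Witten classes are expected to lie inside. This was asked by C.~Faber and R.~Pandharipande \cite{FP} and conjectured in \cite{LP,ABPZ}. It is known for toric and homogeneous varieties \cite{GP1}, for curves \cite{Ja}, for complete intersections \cite{ABPZ}, and for varieties that degenerate into pieces for which it holds \cite{MR}.

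For a $K3$ or abelian surface the virtual class vanishes in every nonzero curve class, so the question concerns the \emph{reduced} virtual class. The results above do not apply to it. A one-parameter family of such surfaces, viewed as a threefold, sees the reduced class only after multiplication by $\lambda_g$.

The known case is that of \emph{primitive} classes on $K3$ surfaces \cite{MPT,Bu}. G.~Oberdieck and R.~Pandharipande \cite{OP} conjecture a cycle-valued multiple cover formula, which would reduce imprimitive classes to primitive ones. They derive its numerical form from a conjectural GW/PT correspondence. The numerical form tests only pairings with tautological classes, so it does not decide whether a class is tautological. For abelian surfaces, the primitive invariants were determined in \cite{BOPY} and the stationary imprimitive ones by T.~Blomme and F.~Carocci \cite{BC}. We know of no earlier proof that the classes of an abelian surface are tautological for all insertions.

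\begin{theorem}\label{t:A}
Let $S$ be a projective $K3$ surface or an abelian surface, and let $\beta\neq0$ be an effective class of any divisibility. All reduced Gromov--Witten classes of $(S,\beta)$, in every genus and with arbitrary descendent insertions, are tautological in cohomology.
\end{theorem}

The method also applies to surfaces of arbitrarily large geometric genus, with the reduced class of M.~Kool and R.~Thomas \cite{KT}.

\begin{theorem}\label{t:B}
Let $S$ be a smooth projective surface with a genus one fibration $S\to\PP^1$ whose fibres are integral. Let $\beta$ be an effective class of positive degree on the fibres. All reduced Gromov--Witten classes of $(S,\beta)$ are tautological in cohomology.
\end{theorem}

The fibration need not have a section. We do not use the multiple cover formula, and we make no claim in the Chow ring.

\subsection{Contents of the paper}
We degenerate the surface to a union of rational or ruled surfaces glued along elliptic curves, and then vary the gluing by translations. Curves of degree $m$ over the base exist only when the translations are $m$-torsion. Integrating over all translations therefore gives an identity
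\[
 \sum_{s\ m\text{-torsion}}\big(\text{reduced class of the surface twisted by }s\big)
 =\big(\text{a tautological class}\big).
\]
These identities form a triangular system, which we solve by induction.

Several ingredients come from earlier work. Reduced invariants were introduced as invariants of families in \cite{BL}. The degeneration to rational elliptic surfaces is used for primitive classes in \cite{Lee,MPT}, and a formula for imprimitive classes is announced in \cite{MPT}. Torsion refinements of the degeneration formula are developed in \cite{BC}. The replacement of vanishing cohomology by diagonals is due to \cite{ABPZ}; see also \cite{Ob}. Summing over all torsion points lets us work with ordinary, unrefined relative classes.

Section~\ref{s:1} contains the definitions and the conjecture. Section~\ref{s:2} reviews twists of elliptic fibrations and expanded degenerations. Both theorems are proved in Section~\ref{s:3}. A computation with relative diagonals is postponed to Section~\ref{s:4}. We work over $\mathbb C$, and cohomology has rational coefficients unless others are shown.

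\section{Reduced classes and the tautological conjecture}\label{s:1}

\subsection{Tautological classes}
The rings $RH^*(\M_{g,n})\subset H^*(\M_{g,n})$ form the smallest system of $\QQ$-subalgebras closed under push-forward by gluing and forgetful maps. On a product of moduli spaces we take the tensor product of these rings.

We write $\rho$ for the map sending a stable map to the stabilization of its domain. For disconnected domains its target is $\prod_v\M_{g_v,n_v}$, with unstable factors replaced by points.

\subsection{Reduced Gromov--Witten classes}
We need the construction of \cite{KT} in a relative form.

\begin{lemma}\label{l:thick}
Let $I$ be the first infinitesimal neighbourhood of a point $u$ in a smooth variety $U$, and let $\fS$ be an algebraic stack of pure dimension. Let $M$ be a Deligne--Mumford stack over $\fS\times I$ with a relative perfect obstruction theory $\mathbb E$. Suppose that $M\to I$ factors through $u$. Then $\mathbb E$ is also a perfect obstruction theory relative to $\fS\times U$. The resulting virtual class depends on $I$ but not on $U$.
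\end{lemma}

\begin{proof}
Let $\mathfrak m$ be the ideal of $u$. The map $h^{-1}(\mathbb L_{I/U}|_M)\to h^{-1}(\mathbb L_{M/\fS\times U})$ factors through the zero map $\mathfrak m^2/\mathfrak m^3\otimes\cO_M\to\mathfrak m/\mathfrak m^2\otimes\cO_M$. Hence
\[
 \tau_{\ge-1}\mathbb L_{M/\fS\times U}\cong\tau_{\ge-1}\mathbb L_{M/\fS\times I}.
\]
The intrinsic normal cone relative to $\fS\times U$ is $\mathfrak c_{M/\fS}\times T_uI$, which does not involve $U$.
\end{proof}

We denote this class by $[M]^{\red}$. It is a virtual pull-back, so it commutes with Gysin restriction to Cartier divisors of $\fS$ \cite{Man}.

Let $S$ be a smooth projective surface and $\beta$ a curve class such that
\begin{equation}\label{e:surj}
 \cup\,\beta:H^1(S,T_S)\longrightarrow H^2(S,\cO_S)\quad\text{is surjective.}
\end{equation}
Choose a first order deformation $S_I\to I$ whose tangent space maps isomorphically onto $H^2(\cO_S)$. By \cite[\S2]{KT}, the space of stable maps of class $\beta$ to the fibres of $S_I$ lies over the closed point. Lemma~\ref{l:thick}, with $\fS$ a point, then gives the reduced class
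\[
 [\M_{g,n}(S,\beta)]^{\red},\qquad\text{of dimension }\ g-1-K_S\cdot\beta+n+p_g(S).
\]
In \cite{KT} the cone and the obstruction bundle are both divided by $T_uI$, which gives the same class. It is independent of the choice of $S_I$ and invariant under deformations of $(S,\beta)$ along which \eqref{e:surj} holds. For $K3$ and abelian surfaces it is the usual reduced class.

An \emph{insertion} is a class $\gamma=\prod_i\psi_i^{a_i}\cdot\ev^*\alpha$ with $\alpha\in H^*(S^n)$. For $2g-2+n>0$ put
\[
 \C(S,\beta;\gamma)=\rho_*\big(\gamma\cap[\M_{g,n}(S,\beta)]^{\red}\big)\in H^*(\M_{g,n}).
\]
We set this to zero if $\beta$ is not an effective integral class.

\subsection{The conjecture}
The reduced form of the conjecture of \cite{LP,ABPZ} reads as follows.

\begin{conjecture}\label{c:main}
For a $K3$ or abelian surface $S$, every class $\C(S,\beta;\gamma)$ lies in $RH^*(\M_{g,n})$.
\end{conjecture}

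Theorem~\ref{t:A} asserts this conjecture.

\begin{remark}
For irreducible holomorphic symplectic varieties of dimension $2d\ge4$, the primary reduced classes are tautological for simple reasons. In genus $0$ all cohomology is tautological. Suppose $g\ge1$. Unit insertions give pull-backs, and $H^1$ of the target vanishes. The reduced dimension is $(2d-3)(1-g)+1+n$, so the remaining classes lie in $H_{\le2}(\M_{g,n})$. These groups are tautological by \cite{AC} and hard Lefschetz. Thus surfaces are the essential case.
\end{remark}

\section{Review of elliptic twists and expanded degenerations}\label{s:2}

\subsection{Twists}\label{s:twists}
Let $\pi:X\to P$ be a Weierstrass fibration over a reduced base, with smooth generic fibres and fundamental line bundle $\cL$. The smooth locus of $\pi$ is a group scheme $J=\Pic^0(X/P)$ acting on $X$, and
\[
 \Lie J=R^1\pi_*\cO_X=\cL^{-1}.
\]
Fix $m\ge1$. A class $\xi\in H^1_{\text{\'et}}(P,J[m])$ defines a twist $X^\xi\to P$, \'etale locally isomorphic to $X$. We use three facts.

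\smallskip\noindent(T1) The zero section and the $m$-th division polynomial define a divisor $Z\subset X$, finite and flat over $P$, of class $m^2[0]+(m^2-1)c_1(\cL)$. It is the closure of $J[m]$, so it descends to a relatively ample divisor on $X^\xi$. Put
\[
 B=\frac{[Z]-(m^2-1)c_1(\cL)}{m^2}\in H^2(X^\xi).
\]
For $\xi=0$ this is the class of the zero section. When $P$ is a curve, $F$ denotes the class of a fibre, and $B\cdot F=1$.

\smallskip\noindent(T2) Translation by $x\in J$ acts on $\Pic^m(X/P)$ by adding $mx$. So the trivialization given by $\cO(m[0])$ descends to an isomorphism $\Pic^m(X^\xi/P)\cong J$. A line bundle $L$ on $X^\xi$ of fibre degree $m$ therefore defines a section $\sigma(L)$ of $J$.

\smallskip\noindent(T3) Let $P$ be a smooth projective curve and let $X$ be smooth. Regluing $S=X^\xi$ by $\exp(\epsilon\kappa)$, for $\kappa\in H^1(P,\cL^{-1})$, gives a first order deformation of $S$. Contracting its Kodaira--Spencer class with $\beta$ factors through the fibre degree $H^1(\Omega_S)\to H^0(R^1\pi_*\omega_\pi)$. The result is $\pm(\beta\cdot F)\kappa$ in $H^2(\cO_S)=H^1(P,\cL^{-1})$. In particular \eqref{e:surj} holds if $\beta\cdot F\ne0$.

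\begin{lemma}\label{l:sigma}
Let $P$ be a smooth projective curve and let $X$ be smooth. Let $L$ be a line bundle on $X^\xi$ with $c_1(L)\in mB+\QQ F$.
\begin{enumerate}
\item If $P=\PP^1$ and $\deg\cL\ge1$, then $\sigma(L)=0$.
\item If $X=P\times E$, then $\sigma(L):P\to E$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
For some $a\geq1$, the bundle $L^{\otimes am}(-aZ)$ is a pull-back from $P$ times an element of $\Pic^0(X^\xi)$. Hence $am\,\sigma(L)$ is the section defined by that element. In case (1), $H^1(X^\xi,\cO)=0$, so $\sigma(L)$ is torsion. It is zero because $X$ is simply connected, which gives $H^0(P,J[am])=0$. In case (2), $am\,\sigma(L)$ deforms to the zero map, so $\sigma(L)$ is constant.
\end{proof}

Every pair $(S,\beta)$ in Theorem~\ref{t:B} is such a twist. Indeed, let $X$ be the Jacobian fibration, $m=\beta\cdot F$, and $c_1(L)=\beta$. The points $x$ of the smooth loci of the fibres with $\cO(mx)\cong L|_{\text{fibre}}$ form a $J[m]$-torsor $\xi$. Then $S=X^\xi$, and $L^{\otimes m}(-Z)$ is pulled back from $\PP^1$. Hence
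\begin{equation}\label{e:beta}
 \beta=mB+hF,\qquad h\in\QQ.
\end{equation}

\subsection{Monodromy}
Let $X\to\PP^1$ be a smooth Weierstrass surface with $k=\deg\cL\ge2$. Write $\mathsf U$ for the hyperbolic plane and put
\[
 N=H^1(\PP^1,R^1\pi_*\ZZ)\cong\mathsf U^{2k-2}\oplus E_8(-1)^k .
\]
Then $H^1(\PP^1,J[m])=N/mN$. Translations act trivially on $R^1\pi_*\QQ$, so every twist satisfies
\[
 H^2(X^\xi)=\QQ B\oplus\QQ F\oplus N_\QQ,
\]
where $N_\QQ$ is the orthogonal complement of $B$ and $F$.

\begin{theorem}[{\cite[\S4]{dJF}}]\label{t:mono}
The smooth Weierstrass surfaces over $\PP^1$ with given $k\ge2$ form a connected family. Its monodromy group on $N$ is the subgroup $O^+(N)$ preserving the orientation of maximal positive subspaces.
\end{theorem}

This group contains the reflections in $(-2)$-vectors. By Eichler's criterion it is transitive on primitive vectors of given square. By proper base change, a twist extends \'etale locally over the family. Therefore classes $\xi$ in one $O^+(N)$-orbit give deformation equivalent triples $(X^\xi,B,F)$, and the stabilizer of $\xi$ acts by monodromy on the cohomology of $X^\xi$.

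\subsection{Expanded degenerations}\label{s:exp}
Let $\cP\to\Delta$ be a family of nodal curves over a smooth curve, with smooth total space. Let $W\to\cP$ be a fibration that is smooth near the nodes, with $W\to\Delta$ smooth elsewhere. We use the degeneration theory of J.~Li \cite{Li} in the form given by D.~Abramovich and B.~Fantechi \cite{AF}.

An expansion inserts a chain of rational curves at each node and gives the new nodes an orbifold structure. This yields $\cP'\to\cP$ and $W'=W\times_\cP\cP'$. The stack $\fT$ of expansions is flat over $\Delta$ of relative dimension $0$. A stable map $\Sigma\to W'$ is required to be \emph{transversal}, so that $\Sigma\to\cP'$ is \'etale over the nodes. Its markings lie in the smooth locus.

The stack of such maps has a perfect obstruction theory relative to $\fT$. It is the usual one for maps to the fibres of a flat family. So it is also defined when $W$ depends on further parameters, and it commutes with base change. If $W$ is projective over $\Delta$ and the degree is fixed, the stack is proper over $\Delta$. These constructions are local around each double curve. We expand the double curves independently and, as in \cite{Ja,BOPY}, allow one that does not disconnect the fibre.

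The diagonals of the smooth loci of $W'/\fT$ and $\cP'/\fT$ are sections of smooth morphisms, so they have cohomology classes. Their pull-backs by the markings $i,j$ are the \emph{relative diagonals}
\[
 \delta_{ij}\in H^4,\qquad \bar\delta_{ij}\in H^2 .
\]
On a smooth fibre they are the pull-backs of the ordinary diagonals of the surface and of the base curve. The same definition applies to relative stable maps.

Finally, we need the cycle-valued form of the reconstruction theorem of \cite{MP}. It is established in the proof of \cite[Theorem~E]{ABPZ}, and for normal crossings pairs in \cite{MR}.

\begin{theorem}\label{t:rel}
Let $D$ be a smooth divisor in a smooth projective variety $Y$. Suppose that the descendent Gromov--Witten classes of $Y$ and of $D$ are tautological. Then so are the relative classes of $(Y,D)$, with descendent insertions at the interior markings and arbitrary classes of $H^*(D)$ at the relative markings.
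\end{theorem}

The hypothesis holds for elliptic curves \cite{Ja}, for $\PP^1\times E$ by the product formula \cite{Beh}, and for rational surfaces, which deform to toric surfaces \cite{GP1}.

\section{Proof of the conjecture}\label{s:3}

\subsection{Outline of the proof}
The proof has four steps.

\medskip\noindent\textbf{(1)}. We construct two degenerations with double curves $E_1,\dots,E_p$, where $p$ is the geometric genus of the smooth fibre.

\medskip\noindent\textbf{(2)}. We show that no curve of fibre degree $m$ survives a first order twist (Proposition~\ref{p:rigid}). This extends the reduced class across the singular fibre.

\medskip\noindent\textbf{(3)}. We reglue the singular fibre by all translations in $T=\prod E_i$. The resulting formula (Theorem~\ref{t:sum}) shows that a sum of reduced classes indexed by $T[m]$ is tautological.

\medskip\noindent\textbf{(4)}. Monodromy reduces all insertions to those allowed in Step (3), and induction isolates one term of the sum.

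\subsection{Two degenerations}
Let $(\Delta,0)$ be a smooth affine pointed curve, which we replace by \'etale neighbourhoods of $0$ as needed. We take a projective family of curves $\cP\to\Delta$, with smooth total space and smooth fibres for $t\ne0$, and a Weierstrass fibration $\cX\to\cP$ of one of two kinds.

\smallskip\noindent\textbf{Case (R).} Fix $k\ge2$, a rational elliptic surface with integral fibres, and two of its smooth fibres. Glue $k$ copies of the surface into a chain by identity maps, using the two fibres alternately. This is a Weierstrass fibration over a chain $\cP_0$ of rational curves with $p=k-1$ nodes. Since $\cL$ has degree one on each component, $\cL$ and the Weierstrass coefficients extend to a smoothing $\cP$.

\smallskip\noindent\textbf{Case (A).} Let $\cP_0$ be an irreducible nodal curve of genus one, and let $\cX=\cP\times E$. Here $p=1$.

\smallskip
In both cases $\cX$ is smooth, and for $t\ne0$ the fibre $\cX_t$ is smooth with $p_g=p$. Let $E_1,\dots,E_p$ be the fibres over the nodes and put $T=\prod E_i$. Order the two branches at each node. Gluing trivial torsors on the normalization gives maps
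\begin{equation}\label{e:glue}
 T[m]\longrightarrow H^1(\cP_0,J[m]),\qquad
 \Lie T\xrightarrow{\ \sim\ }H^1(\cP_0,\cL^{-1}).
\end{equation}
The second is an isomorphism by the normalization sequence, since $\cL^{-1}$ is $\cO(-1)$ on each component in Case (R) and is trivial in Case (A).

By proper base change we may assume that every $\xi\in H^1(\cP_0,J[m])$ extends to $\cP$. The twist $W=\cX^\xi$ is smooth, and it is projective over $\Delta$ by (T1). It carries the class $B$ and the class $F$ of the preimage of a section of $\cP\to\Delta$. Let $Y$ be the normalization of $W_0$, and let $D\subset Y$ be the preimage of the double curves. In Case (A), $Y=\PP^1\times E$. In Case (R), each component of $Y$ has $K=-F$ and $H^1(\cO)=0$, so it is rational.

Fix $g$, $n$ and $h\in\QQ$, and put $\beta=mB+hF$. Let $K(W)$ be the stack of connected stable maps to expansions of the fibres $W_t$ whose class in $H_2(W_t)$ is $\beta\cap[W_t]$. The kernel of $H_2(Y)\to H_2(W_0)$ is spanned by differences of fibres. So over $t=0$ such a map has class in $mB+\QQ F$ on each component of $Y$.

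\begin{lemma}\label{l:proper}
The stack $K(W)$ is open and closed in the stack of all stable maps to expansions. In particular it is proper over $\Delta$.
\end{lemma}

\begin{proof}
This can be checked in the analytic topology, and it is clear away from $0$. Near $0$, the image of the class of a map in $H_2(W_0)$ is locally constant. It thus suffices to show that $H_2(W_t)\to H_2(W_0)$ is injective on algebraic classes. The kernel is spanned by tubes over loops in the $E_i$. It is isotropic and orthogonal to an ample class of $W$. The Hodge index theorem shows that it contains no nonzero algebraic class.
\end{proof}

\subsection{The reduced class in the family}
The module $H^1(\cP,\cL^{-1})$ is locally free of rank $p$ and commutes with base change. Choose a basis $\kappa_1,\dots,\kappa_p$ extending the image of a basis of $\Lie T$ under \eqref{e:glue}. Let $I$ be the first infinitesimal neighbourhood of $0\in\Lie T$, with the dual coordinates $\epsilon_i$. Regluing $W\times I$ by $\exp(\sum\epsilon_i\kappa_i)$ gives a family $W_I\to\cP\times I$. Let $K(W_I)\to\fT\times I$ be its stack of stable maps of class $\beta$.

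\begin{proposition}\label{p:rigid}
The morphism $K(W_I)\to I$ factors through the closed point. Hence $K(W_I)=K(W)$.
\end{proposition}

\begin{proof}
Let $A$ be an Artin local $\mathbb C$-algebra and $f:\Sigma\to W'_A$ an $A$-point of $K(W_I)$. Write $\cP'_A$ for the expanded base curve. We must show that each $\epsilon_i$ vanishes in $A$.

The complex $Rf_*\cO_\Sigma$ is perfect. Where $W'_A$ is smooth over $A$, this holds because $\Sigma$ is flat over $A$. Near the double curves, it holds because $\Sigma$ is flat over $\cP'_A$ and $W'_A$ is smooth over $\cP'_A$. Its determinant is therefore a line bundle $L$. On the closed fibre, away from the double curves, $L$ is the bundle of the image cycle of $f$. So $L$ has fibre degree $m$.

By (T2), $\Pic^m(W'_A/\cP'_A)$ is the $J$-torsor with cocycle $\exp(m\sum\epsilon_i\kappa_i)$. The bundle $L$ is a section of it. In \v Cech notation, we obtain local sections $\sigma_a$ of $J$ with
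\[
 \sigma_a-\sigma_b=\exp\Big(m\sum_i\epsilon_i\kappa_{i,ab}\Big).
\]

Modulo the maximal ideal of $A$, the $\sigma_a$ glue to a section of $J$. On an inserted component this section is a map from a rational curve to some $E_i$, hence constant. On the other components Lemma~\ref{l:sigma} applies. By connectedness the section is zero in Case (R) and constant in Case (A). In the latter case we subtract the constant from every $\sigma_a$.

Now each $\sigma_a$ vanishes modulo a nilpotent ideal, so it has a logarithm in $\Lie J$. The logarithms exhibit $m\sum\epsilon_i\kappa_i$ as a coboundary. But
\[
 H^1(\cP'_A,\cL^{-1})=H^1(\cP_A,\cL^{-1})=\bigoplus_iA\kappa_i .
\]
Hence $\epsilon_i=0$ for all $i$.
\end{proof}

Lemma~\ref{l:thick}, with $\fS=\fT$, now defines $[K(W)]^{\red}$. Its Gysin restriction to $t\in\Delta$ is the class $[K(W_t)]^{\red}$ defined in the same way. For $t\neq0$ this is the reduced class of the surface $W_t$, by (T3). Since $K(W)$ is proper over $\Delta$, every $\gamma\in H^*(K(W))$ satisfies
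\begin{equation}\label{e:spec}
 \rho_*\big(\gamma\cap[\M_{g,n}(W_t,\beta)]^{\red}\big)=\rho_*\big(\gamma\cap[K(W_0)]^{\red}\big).
\end{equation}

\subsection{The sum over torsion points}
In Case (A), multiplication by $m$ on $E$ descends to a morphism $q:\cX^\xi\to E$.

\begin{definition}
An insertion is \emph{admissible} if it is a product of $\psi$-classes and of the following classes, with the diagonals placed on disjoint pairs of markings:
\begin{itemize}
\item in Case (R), the classes $\ev_i^*B$, $\ev_i^*F$ and $\delta_{ij}$;
\item in Case (A), the classes $\ev_i^*q^*\alpha$ for $\alpha\in H^*(E)$, $\ev_i^*F$ and $\bar\delta_{ij}$.
\end{itemize}
\end{definition}

An admissible insertion makes sense on $K(\cX^{\xi+s})$ for every $s\in T[m]$. All the surfaces $\cX_0^{\xi+s}$ have the same normalization $Y$, and the pull-backs of $B$, $F$ and $q^*\alpha$ to $Y$ do not depend on $s$.

A \emph{splitting} $\eta$ is a choice of discrete data for a possibly disconnected relative stable map to $(Y,D)$. It has $\ell_i$ ordered relative markings on each of the two copies of $E_i$, with matching contact orders. We require that gluing these markings gives a connected curve of genus $g$ and class $\beta$. There are finitely many splittings with nonempty moduli space $K_\eta$.

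Put $E_\eta=\prod E_i^{\ell_i}$, and let $\ev_D=(\ev^+,\ev^-):K_\eta\to E_\eta\times E_\eta$ be the evaluation at the relative markings. The group $T$ acts on $E_\eta$ by translation. The action is free because $m>0$ forces $\ell_i\ge1$. Define
\[
 \Gamma_\eta=\{(x,x+s):x\in E_\eta,\ s\in T\}\subset E_\eta\times E_\eta .
\]
Let $\iota_\eta$ be the map to $\M_{g,n}$ that glues and stabilizes the domains. It is a composite of gluing and forgetful maps.

\begin{theorem}\label{t:sum}
There are rational numbers $c_\eta$ such that, for $t\ne0$ and every admissible $\gamma$,
\begin{equation}\label{e:sum}
 \sum_{s\in T[m]}\C(\cX_t^{\xi+s},\beta;\gamma)
 =\sum_\eta c_\eta\,\iota_{\eta*}\rho_*\Big(\gamma\cdot\ev_D^*[\Gamma_\eta]\cap[K_\eta]^{\vir}\Big).
\end{equation}
\end{theorem}

\begin{proof}
Let $V\to T$ be the flat family obtained from $Y\times T$ by composing the gluing of $\cX_0^\xi$ with translation by $s\in T$. Let $K(V/T)$ be the stack of stable maps to expansions of its fibres, with the same curve classes on $Y$ as before. We compute its virtual class relative to $\fT_0\times T$ in two ways.

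\smallskip\emph{Support.} A map to an expansion of $V_s$ defines a line bundle $L$, as in Proposition~\ref{p:rigid}. By Lemma~\ref{l:sigma}, the section $\sigma(L|_Y)$ has the same value on the two branches of each node. Along the inserted components it is constant. By (T2), the gluing shifts it by $ms_i$. Hence $ms=0$.

For $s\in T[m]$ put $W=\cX^{\xi+s}$. By the choice of the $\kappa_i$, the restriction of $V$ to the first infinitesimal neighbourhood of $s$ is the fibre of $W_I$ over $t=0$. So Proposition~\ref{p:rigid} shows that the ideal of $s$ and its square generate the same ideal on $K(V/T)$. Near the fibre over $s$ this ideal is zero, by Nakayama's lemma. Thus $K(V/T)$ is the disjoint union of the proper stacks $K(\cX_0^{\xi+s})$. Lemma~\ref{l:thick} with $U=T$ gives
\[
 [K(V/T)]^{\vir}=\sum_{s\in T[m]}[K(\cX_0^{\xi+s})]^{\red}.
\]
Together with \eqref{e:spec}, this yields the left side of \eqref{e:sum}.

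\smallskip\emph{Cutting.} We follow the proof of the degeneration formula in \cite[\S5]{AF}, with $T$ as a parameter. Its first part replaces $\fT_0$ by the stack of expansions with a chosen double curve over each node. The virtual class is recovered by push-forward, with rational weights given by the orbifold indices. This part takes place on the base of the obstruction theory, so it applies to $\fT_0\times T$.

The second part cuts target and domain along the chosen double curves. Here the cut target is an expansion of the constant family $Y\times T$. Up to a gerbe and the ordering of the new markings, the piece of type $\eta$ is the fibre product
\[
\begin{array}{ccl}
 K^{\rm gl}_\eta&\longrightarrow&K_\eta\times T\\
 \downarrow&&\quad\downarrow{\scriptstyle(\ev^++s,\ \ev^-)}\\
 E_\eta&\xrightarrow{\ \mathrm{diag}\ }&E_\eta\times E_\eta .
\end{array}
\]
The relative obstruction theories in the top row are related by the normalization sequence of the domain. Its third term is the sum of the tangent lines of the $E_i$ at the cut nodes, which is the normal bundle of the diagonal. Both theories hold $s$ fixed, so this is the compatibility proved in \cite{AF}. Functoriality \cite{Man} gives
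\[
 [K_\eta^{\rm gl}]^{\vir}=\mathrm{diag}^!\big([K_\eta]^{\vir}\times[T]\big).
\]
The push-forward of this class to $K_\eta$ is $\ev_D^*[\Gamma_\eta]\cap[K_\eta]^{\vir}$. Cutting changes nothing near the interior markings, so $\gamma$ pulls back to the insertion of the same name on $K_\eta$. This yields the right side of \eqref{e:sum}.
\end{proof}

\begin{corollary}\label{c:sum}
The left side of \eqref{e:sum} is tautological.
\end{corollary}

\begin{proof}
Take the K\"unneth decomposition of $[\Gamma_\eta]$ and apply Proposition~\ref{p:diag} below.
\end{proof}

\subsection{Conclusion of the proof}
We use one observation twice. Suppose the monodromy group of $(S,\beta)$ has a subgroup with reductive Zariski closure $G$. The linear map $\alpha\mapsto\C(S,\beta;\prod\psi_i^{a_i}\ev^*\alpha)$ is $G$-invariant, so it factors through the projection of $H^*(S^n)$ onto its $G$-invariants. It therefore suffices to treat invariant $\alpha$.

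\begin{proof}[Proof of Theorem~\ref{t:B}]
Write $S=X^\xi$ and $\beta=mB+hF$ as in \eqref{e:beta}, and let $k=\deg\cL$. If $k\le1$, then $S$ is rational or $\PP^1\times E$. The reduced class is then the ordinary one, and the result is known. So let $k\ge2$. By Theorem~\ref{t:mono} we may take $X=\cX_t$ in Case (R), with $t$ near $0$. We fix $m$ and $h$, and use descending induction on the order $r$ of $\xi\in N/mN$.

\smallskip\emph{Choice of $\xi$ in its orbit.} The normalization sequence gives
\[
 0\longrightarrow\bigoplus_iH^1(E_i,\ZZ)\longrightarrow H^1(\cP_0,R^1\pi_*\ZZ)\longrightarrow E_8(-1)^k\longrightarrow0 .
\]
The cup product form on the middle term is pulled back from the quotient, and the specialization map to $N$ preserves it. A splitting of the sequence thus gives an orthogonal summand $\Lambda\cong E_8(-1)^k$ of $N$. The image $N'$ of the first term is an isotropic subgroup of $\Lambda^\perp$. Classes in $\Lambda/m\Lambda$ extend over $\cP$, and the classes coming from $T[m]$ are the reductions of elements of $N'$.

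Write $\xi=(m/r)x \bmod m$ with $x\in N$ primitive. After applying $O^+(N)$ we have $x=e+af$, where $e,f$ is a standard basis of a hyperbolic plane. Subtracting a multiple of $r$ from $a$ does not change $\xi$, so we may assume $a<0$. The lattice $\Lambda$ has a primitive vector of square $2a$: add a root of the first summand to a vector of square $2a+2$ in the second. Applying $O^+(N)$ again, we may assume $x\in\Lambda$.

\smallskip\emph{Insertions.} The stabilizer of $\xi$ has finite index in $O(N)$. It contains a reflection, because $e+af$ is orthogonal to some $(-2)$-vector. By Borel's density theorem its Zariski closure is the full orthogonal group of $N_\QQ$. By Weyl's first fundamental theorem, the invariants in $H^*(S^n)$ are spanned by products of the classes $1,B,F,BF$ and of the dual of the form on $N$, placed on disjoint pairs. This dual form differs from the diagonal of $S$ by products of $1,B,F,BF$. So it suffices to treat admissible $\gamma$.

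\smallskip\emph{Induction.} Let $v\in N'$. The projection of $\xi+v$ to $\Lambda/m\Lambda$ is $\xi$, so the order of $\xi+v$ is a multiple of $r$. If it exceeds $r$, the corresponding term on the left of \eqref{e:sum} is tautological by induction. This case does not occur when $r=m$.

If the order equals $r$, then $v=(m/r)v_0$ with $v_0\in\Lambda^\perp$ isotropic. The vector $x+v_0$ is primitive and has the same square as $x$. So $\xi+v$ lies in the orbit of $\xi$. Admissible insertions are preserved by deformation, and the corresponding term equals $\C(S,\beta;\gamma)$.

The term $s=0$ is of the second kind. By Corollary~\ref{c:sum}, a positive multiple of $\C(S,\beta;\gamma)$ is tautological.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:A}]
Let $m$ be the divisibility of $\beta$. The deformation class of $(S,\beta)$ is determined by $m$, $\beta^2$ and the type of $S$; see \cite[\S2]{OP}. So we may assume $\beta=m(B+h_0F)$ with $h_0\in\ZZ$, on a Weierstrass $K3$ surface or on a product of elliptic curves. The $K3$ case is now contained in Theorem~\ref{t:B}.

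For abelian surfaces we use induction on $m$. Take $S=\cX_t=\cP_t\times E$ in Case (A), with $t$ near $0$. Varying the first factor gives the monodromy group $SL_2(\ZZ)$ on $H^1(\cP_t)$. The $SL_2$-invariants of $H^*(\cP_t^n)$ are spanned by products of point classes and of diagonals on disjoint pairs. Since multiplication by $m$ is invertible on $H^*(E)$, it suffices to treat admissible $\gamma$.

Apply Corollary~\ref{c:sum} with $\xi=0$. Let $s\in E[m]$ have order $r>1$. The twist $\cX_t^s$ is a quotient of a product of elliptic curves by translations, so it is an abelian surface. The torsor defining it has monodromy group generated by $s$. Hence each component of $Z$ is an elliptic curve of class $rB$. The class of an elliptic curve in an abelian surface is primitive, so $B$ is not integral on $\cX_t^s$.

It follows that $\beta/m$ is not integral there. If $\beta$ is not integral, the term indexed by $s$ vanishes. Otherwise the divisibility of $\beta$ is a proper divisor of $\beta\cdot F=m$, and the term is tautological by induction. The only remaining term is $\C(S,\beta;\gamma)$, which is therefore tautological. This proves Conjecture~\ref{c:main}.
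\end{proof}

\section{Relative classes with diagonal insertions}\label{s:4}

It remains to prove the statement used in Corollary~\ref{c:sum}. For $\delta_{ij}$ the argument is the splitting of relative nodes from \cite{ABPZ}; see also \cite{Ob}. We include it because we also need $\bar\delta_{ij}$.

\begin{proposition}\label{p:diag}
Let $Y$ be a disjoint union of rational elliptic surfaces and surfaces $\PP^1\times E$, and let $D$ be a union of smooth elliptic fibres. Let $K$ be a moduli space of possibly disconnected relative stable maps to $(Y,D)$. Let $\gamma$ be a product of evaluation classes, of $\psi$-classes at interior markings, and of relative diagonals $\delta_{ij}$ or $\bar\delta_{ij}$ on disjoint pairs. Then $\rho_*(\gamma\cap[K]^{\vir})$ is tautological.
\end{proposition}

\begin{proof}
We use induction on the number of diagonals, for all $(Y,D)$ at once. If there are none, the class is a product over the connected components of the domain, and Theorem~\ref{t:rel} applies.

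Suppose $\gamma$ contains a diagonal on the pair $i,j$. Let $D_a$ be the components of $D$. The map $(\ev_i,\ev_j)$ lifts to the blow-up
\[
 b:\widetilde{Y\times Y}\longrightarrow Y\times Y
\]
along $\coprod_aD_a\times D_a$. The classes $\delta_{ij}$ and $\bar\delta_{ij}$ are the pull-backs of the strict transforms of the diagonal $\Delta_Y$ and of the preimage $\bar\Delta$ of the diagonal of the base. Let $e_a$ be the inclusion of the exceptional divisor over $D_a\times D_a$, and let $b_a$ be its projection to $D_a\times D_a$. By the blow-up formula, the two strict transforms have classes
\[
 b^*[\Delta_Y]-\sum_ae_{a*}b_a^*[\Delta_{D_a}]
 \qquad\text{and}\qquad
 b^*[\bar\Delta]-\sum_ae_{a*}1 .
\]
In each case the first term gives ordinary evaluation classes, and the induction hypothesis applies to it.

The exceptional divisor pulls back to the divisor of $K$ on which the target breaks along $D_a$ with both markings beyond the break. By the splitting formula \cite{Li,ABPZ}, its intersection with $[K]^{\vir}$ is a rational combination of classes obtained by gluing, along diagonals of $D_a$, a space of relative maps to $(Y,D)$ and a space of rubber maps to $\PP^1\times D_a$. The markings $i,j$ lie on the rubber.

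The gluing diagonals and $[\Delta_{D_a}]$ expand into evaluation classes by the K\"unneth formula. Each remaining relative diagonal vanishes if its markings lie on different sides of the break. Otherwise it restricts to the relative diagonal on the side containing them.

Finally we rigidify the rubber at the marking $i$ \cite[Lemma~2]{MP}. The rubber space is the locus in the space of relative maps to $(\PP^1\times D_a,\{0,\infty\}\times D_a)$ where this marking maps to $\{1\}\times D_a$. Its virtual class is obtained by inserting $\ev_i^*F$. The identification preserves $\psi$-classes, evaluations to $D_a$ and relative diagonals.

Both factors are now classes of the kind in the statement, with fewer diagonals. They are tautological by induction, and so is their push-forward under gluing.
\end{proof}

\end{document}
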